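\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,thm-restate,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{definition}{Definition}
\newtheorem{conjecture}{Conjecture}
\newtheorem{question}{Question}
\newtheorem{problem}{Problem}
\newcommand{\Ot}{\tilde O}
\newcommand{\Omt}{\widetilde\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}

\title{Thorup--Zwick Stretch in Linear Space:\\ Trading Space for Query Time in Distance Oracles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The approximate distance oracle (ADO) of Thorup and Zwick answers queries with stretch $2\ell-1$ using $O(\ell n^{1+1/\ell})$ space. On a sparse graph, this is polynomially larger than the input. Kadria and Roditty recently proved, under a girth conjecture, that the overhead is unavoidable for the pivot-based oracles that achieve polylogarithmic query time.

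We show that the whole overhead can be moved from the space to the query time, with no loss in stretch. For every fixed $\ell\ge2$, every weighted undirected graph with $m$ edges has an ADO with stretch $2\ell-1$, \emph{linear} space $O(m)$, and query time $\Ot(m^{1/\ell})$. The best stretch previously known with these resources, even for sparse graphs, was $4\ell-5$, due to Agarwal, Godfrey, and Har-Peled (2011). More generally, space and query time can be exchanged one for one: for every integer $k\ge2$ and all $S\ge m$ and $T\ge1$ with $S\cdot T\ge mn^{2/k}$, there is a stretch-$k$ ADO with space $\Ot(S)$ and query time $\Ot(T)$.

The same technique gives $\beta$-hop pivot-based ADOs and $(\beta+1)$-hop hopsets of size $\Ot(mn^{1/\ell})$ and stretch $2\ell/\beta+O(\beta)$. This matches the leading term of the lower bounds of Kadria and Roditty for every hopbound.
\end{abstract}

\section{Introduction}

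Let $G=(V,E)$ be a connected undirected graph with $n$ vertices, $m$ edges, and positive real edge weights, and let $d(u,v)$ be the distance between $u$ and $v$. An \emph{approximate distance oracle} (ADO) with \emph{stretch} $k$ answers a query $(u,v)$ with a number between $d(u,v)$ and $k\cdot d(u,v)$.

For every integer $\ell\ge1$, Thorup and Zwick~\cite{TZ05} achieve stretch $2\ell-1$ with space $O(\ell n^{1+1/\ell})$ and query time $O(\ell)$. On dense graphs, the Erd\H{o}s girth conjecture implies that this much space is needed however slow the queries are. On sparse graphs ($m=O(n)$) the input itself is smaller than the oracle, so superlinear space can only be the price of fast queries. The problem is to determine this price.

Kadria and Roditty~\cite{KR26} studied one extreme, that of $\Ot(1)$ query time.\footnote{The notation $\Ot,\Omt$ hides factors polylogarithmic in $n$. We assume that the stretch is $O(\log n)$, since at that point $n^{1/\ell}=O(1)$. Space is measured in words, and a word holds a vertex name or a distance.} They observed that the best known oracles there are \emph{pivot-based}, and proved under a girth conjecture that such oracles need $\Omt(m^{1+2/(k+1)})$ space for stretch $k$. They call this bound the \emph{stretch--space curve}.

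At the other extreme, the space is linear. Here the best result we know of is due to Agarwal, Godfrey, and Har-Peled~\cite{AGH11}: on sparse graphs, query time $O(m^{1/\ell})$ gives stretch $4\ell-5$. Thus a factor of $m^{1/\ell}$ buys stretch about $2\ell$ when it is spent on space, but only about $4\ell$ when it is spent on time.

\begin{question}
Is query time as valuable as space? In particular, is stretch $2\ell-1$ possible with linear space and query time $\Ot(m^{1/\ell})$?
\end{question}

Our main result is a positive answer. It is unconditional and holds for graphs of every density.

\begin{restatable}{theorem}{thmlinear}\label{thm:linear}
For every integer $\ell\ge2$, every weighted undirected graph has a $(2\ell-1)$-stretch ADO with space $O(m+\ell^2n)$ and query time $\Ot(m^{1/\ell})$.
\end{restatable}

For example, on sparse graphs, linear space and query time $\Ot(m^{1/3})$ now give stretch $5$ instead of $7$. For a fixed large stretch $k$, the query time drops from roughly $m^{4/k}$ to roughly $m^{2/k}$. On sparse graphs the oracle is built in $\Ot(m^{1+1/\ell})$ expected time, as is the Thorup--Zwick oracle.

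\subsection{Between the Extremes: The Full Trade-Off}

Theorem~\ref{thm:linear} is one end of a trade-off in which the product of space and query time is what matters.

\begin{restatable}{theorem}{thmtradeoff}\label{thm:tradeoff}
Let $k\ge2$ be an integer, and let $S\ge m$ and $T\ge1$ satisfy $S\cdot T\ge mn^{2/k}$. Every weighted undirected graph has a $k$-stretch ADO with space $\Ot(S)$ and query time $\Ot(T)$.
\end{restatable}

For odd $k$ we prove slightly more (Theorem~\ref{thm:oracle}). On sparse graphs, we obtain stretch $2\ell-1$ with space $\Ot(m^{1+p})$ and query time $\Ot(m^q)$ for all $p,q\ge0$ such that
\[
  (\ell-1)(p+q)+\max\{p,q\}\ \ge\ 1 .
\]
This condition is symmetric in space and time. At $q=0$ it is the Thorup--Zwick bound, and at $p=0$ it is Theorem~\ref{thm:linear}. Table~\ref{tab:oracles} compares these bounds with earlier ones.

\begin{table}[t]
\centering\small
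\begin{tabular}{@{}lllll@{}}
\toprule
Reference & Stretch & Space & Query time & Comment\\
\midrule
\cite{TZ05} & $2\ell-1$ & $m^{1+1/\ell}$ & $1$ & \\
\midrule
\cite{AGH11} & $4\ell-5$ & $m$ & $m^{1/\ell}$ & \\
Theorem~\ref{thm:linear} & $2\ell-1$ & $m$ & $m^{1/\ell}$ & \\
\midrule
\cite{KR25} & $2\ell-1-4c$ & $m^{1+1/\ell}$ & $m^{c/\ell}$ & integer $0<c<\ell/2-1$\\
\cite{CLKR26} & $\frac65\ell+7$ & $m^{1+1/\ell}$ & $m^{1/\ell}$ & built in $\Ot(m^{1+1/\ell})$ time\\
Theorem~\ref{thm:tradeoff} & $\lceil 2\ell/(c+1)\rceil$ & $m^{1+1/\ell}$ & $m^{c/\ell}$ & real $0\le c\le\ell-1$\\
\bottomrule
\end{tabular}
\caption{ADOs for weighted graphs with $m=O(n)$. Polylogarithmic factors are omitted.}
\label{tab:oracles}
\end{table}

The product also appears in a lower bound. In a \emph{lookup oracle} (Definition~\ref{def:lookup}), each query vertex generates lists of vertices, and the query intersects these lists or looks up pairs from them in a table of stored distances. This extends the pivot model of~\cite{KR26} by charging the pivots to the query time. Our oracles are of this form.

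\begin{restatable}{theorem}{thmlower}\label{thm:lower}
Fix a real $k\ge1$. Under Conjecture~\ref{conj:girth}, there are arbitrarily large constant-degree graphs on which every $k$-stretch lookup oracle with $\Ot(1)$ patterns, space $S$, and query cost $T$ satisfies $T=\Omt(m^{1/(k+1)})$ or $S\cdot T=\Omt(m^{1+2/(k+1)})$.
\end{restatable}

Hence, in this model and for query times polynomially below $m^{1/(k+1)}$, Theorem~\ref{thm:tradeoff} is optimal up to an additive $1$ in the stretch.

\subsection{More Hops and Hopsets}

Kadria and Roditty~\cite{KR26} also considered estimates made of several stored distances. They proved two lower bounds for structures of size $\Ot(m^{1+1/\ell})$ on sparse graphs, with $\beta$ and $\ell\ge3$ fixed (the definitions are in Section~\ref{sec:prelim}). A pivot-based ADO with $\beta$ hops and $\Ot(1)$ pivots per vertex has stretch at least $2\ell/\beta-1$, under Conjecture~\ref{conj:girth}. A hopset with hopbound $\beta+1$ has stretch at least $2(\ell-1)/\beta-1$, under the Erd\H{o}s girth conjecture. Their Problems~1 and~2 ask for matching constructions. We give them, up to an additive term that does not depend on $\ell$.

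\begin{restatable}{theorem}{thmhops}\label{thm:hops}
Fix integers $\beta,\ell\ge1$, and let $k=2\lceil\ell/\beta\rceil+3\beta-4$. Every weighted undirected graph has an $O(1)$-pivot $\beta$-hop $k$-stretch ADO and a $(k,\beta+1)$-hopset, both of size $\Ot(mn^{1/\ell})$.
\end{restatable}

Under the respective conjectures, the optimal stretch for both problems on sparse graphs is therefore $2\ell/\beta\pm O(\beta)$. The best previous hopsets of this size, due to Chechik, Lifshitz, Kadria, and Roditty~\cite{CLKR26}, have stretch $\frac65\ell+7$ with three hops and $\ell$ with four. Theorem~\ref{thm:hops} gives at most $\ell+3$ and $\frac23\ell+7$, respectively.

\subsection{Related Work}

\paragraph{Oracles with larger query time.}
Porat and Roditty~\cite{PoR13} and Agarwal, Godfrey, and Har-Peled~\cite{AGH11} showed that slower queries allow smaller oracles on sparse graphs. The cases $k=2,3$ of Theorem~\ref{thm:tradeoff} essentially appear in~\cite{AGH11}. With space $\Ot(m+n^{1+1/\ell})$ and query time $\Ot(\frac mn n^{1/\ell})$, the stretch was lowered to $2\ell-O(1)$ in~\cite{AGH11,DJVW22,KR25}. Kadria and Roditty~\cite{KR25} asked whether it can be $\ell$, which is the case $s=t=n^{1/\ell}$ of Theorem~\ref{thm:oracle}. The oracle of~\cite{CLKR26} was the first to lower the coefficient $2$ at this point of the trade-off, and it is faster to construct than ours.

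\paragraph{Lower bounds and hopsets.}
Sommer, Verbin, and Yu~\cite{SVY09} proved that stretch $k$ with $T$ cell probes needs space $n^{1+\Omega(1/(kT))}/\log n$, which says nothing about the query times of Theorem~\ref{thm:linear}. Conditional bounds for constant query time and stretch below $3$ are given in~\cite{PR14,PRT12}. Trade-offs between the stretch and the hopbound of hopsets were studied in~\cite{HP19,BP20,NS22}.

\paragraph{Techniques we build on.}
Sampling by degree and intersecting two searches come from~\cite{AGH11}. Looking at the first vertex at which a shortest path leaves a cluster is the borderline-vertex idea of~\cite{KR25}. Lemma~\ref{lem:proxies} adapts the cluster-shrinking procedure of Thorup and Zwick~\cite{TZ01} to additive weights, which are familiar from shifted clustering~\cite{MPX13}, and its analysis resembles that of least-element lists~\cite{Coh97}. Theorem~\ref{thm:lower} uses the charging argument of~\cite{KR26}. The new ingredient is Lemma~\ref{lem:frames}, which lets a vertex borrow the bunch of another vertex with no loss in radius.

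\paragraph{Organization.}
Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:overview} explains the ideas. Section~\ref{sec:share} proves the two lemmas on sharing bunches. Section~\ref{sec:oracle} proves Theorems~\ref{thm:linear} and~\ref{thm:tradeoff}, Section~\ref{sec:hops} proves Theorem~\ref{thm:hops}, and Section~\ref{sec:lower} proves Theorem~\ref{thm:lower}. Section~\ref{sec:discussion} lists what remains open.

\section{Preliminaries}\label{sec:prelim}

We assume $m\ge n$, since distances in trees are easy, and we write $\mu=m/n$. We fix shortest paths $P(u,v)$, with $P(v,u)$ the reverse of $P(u,v)$. For $R\subseteq V$, let $d_R\ge d$ be the distance in the induced subgraph $G[R]$, and let $\vol(R)=\sum_{w\in R}\deg_G(w)$. A function $h$ on $V$ is \emph{$1$-Lipschitz} if $|h(x)-h(y)|\le d(x,y)$ for all $x,y$.

\begin{definition}[\cite{KR26}]
A \emph{$(k,\beta)$-hopset} is a set of pairs, weighted by their distances, whose addition to $G$ gives all $u,v$ a path with at most $\beta$ edges and length at most $k\cdot d(u,v)$.

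An \emph{$r$-pivot $\beta$-hop $k$-stretch ADO} consists of a set $H$ of weighted pairs, with weights at least their distances, and at most $r$ \emph{pivots} for each vertex, including the vertex itself. All $u,v$ must be joined by a walk in $H$ of length at most $k\cdot d(u,v)$ that is a concatenation of at most $\beta$ pieces $x\to p\to p'\to x'$, where $p$ is a pivot of $x$ and $p'$ is a pivot of $x'$. Steps may be trivial. The step $p\to p'$ is a \emph{hop}, and the size is $|H|$.
\end{definition}

\begin{conjecture}[Girth conjecture for constant degree, as in~\cite{KR26}]\label{conj:girth}
For some constants $\Delta\ge2$ and $C$, there are arbitrarily large $(\Delta+1)$-regular $n$-vertex graphs with girth at least $2\log_\Delta n-C$.
\end{conjecture}

\subsection{Bunches and Truncated Searches}

For nested vertex sets $A_i\supseteq A_{i+1}$, let $p_i(v)$ be a vertex of $A_i$ nearest to $v$, and let $h_i(v)=d(v,A_i)$. Each $h_i$ with $A_i\neq\emptyset$ is $1$-Lipschitz. The \emph{bunch} of $v$ at level $i$ is
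\[
  B_i(v)=\{c\in A_i:\ d(v,c)<h_{i+1}(v)\}.
\]
We use two standard facts, which hold for all $v$ with high probability. If $A_{i+1}$ contains each vertex of $A_i$ independently with probability $1/K$, then $|B_i(v)|=O(K\log n)$. If $A$ contains each $x\in V$ independently with probability $\min\{1,\deg(x)/\tau\}$, then $\vol(\{x:d(v,x)<d(v,A)\})=O(\tau\log n)$. To see both, list the candidates by distance from $v$, and note that a longer prefix of the list is missed with polynomially small probability. We add one fixed vertex to every sample to keep it nonempty. All bunches of size $\Ot(K)$ can be computed in $\Ot(mK)$ time~\cite{TZ05}.

\begin{lemma}[Truncated search]\label{lem:search}
Let $v\in R\subseteq V$, and let $\theta:R\to\mathbb R\cup\{\infty\}$ be accessible in constant time and satisfy $\theta(w)\le\theta(x)+d_R(x,w)$ for all $x,w\in R$. Let $N=\{w\in R:d_R(v,w)<\theta(w)\}$, and let $N^+$ consist of $v$, $N$, and the neighbors of $N$ in $R$. In time $\Ot(1+\vol(N))$, we can list $N^+$ with labels $d_v(w)\ge d_R(v,w)$, with equality on $N$.

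Moreover, let $P(v,u)\subseteq R$, and define its \emph{exit} from $N$ to be its first vertex outside $N$, or $u$ if there is none. Then the exit $w$ lies in $N^+$, and $d_v(w)=d(v,w)$.
\end{lemma}
\begin{proof}
If $w\in N$ and $x$ is on a shortest $v$--$w$ path in $G[R]$, then $d_R(v,x)+d_R(x,w)<\theta(w)\le\theta(x)+d_R(x,w)$, so $x\in N$. Run Dijkstra's algorithm from $v$ in $G[R]$, scanning the edges of $w$ only if its label is below $\theta(w)$. Labels are lengths of paths, so only vertices of $N$ are scanned. By the first observation all of them are scanned, with exact labels. The exit is either $v$ or the successor on $P(v,u)$ of a scanned vertex.
\end{proof}

\section{Technical Overview}\label{sec:overview}

\paragraph{What has to be stored.}
Let $\delta=d(u,v)$. At level $i$, the Thorup--Zwick query tests whether $c=p_i(u)$ is in $B_i(v)$. If it is, we get an estimate of at most $2h_i(u)+\delta$. If it is not, then $h_{i+1}(v)\le h_i(u)+\delta$, and the query moves up one level. With bunches of size $K$, the stretch is about $2\log_Kn$ and the space is about $nK$. We store bunches only at about $n/t$ vertices, called \emph{proxies}. The task of $v$ is to find, in time about $t$, a proxy whose bunch contains $c$.

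\paragraph{Why the nearest proxy fails.}
Write $h=h_{i+1}$. A proxy $z$ near $v$ may be farther from $c$ than $v$ is, and its radius $h(z)$ may be smaller than $h(v)$. A failed test at $z$ then bounds $h(v)$ only up to an extra $\Theta(\delta)$. This error is paid at every level, so it multiplies the stretch by a constant.

\paragraph{Competing with additive weights.}
Instead, we let each vertex $x$ bid $d(x,w)-h(x)$ for each vertex $w$. The \emph{cluster} of $v$ is the set of vertices for which $v$ bids less than every proxy. We can choose the proxies so that all clusters have size about $t$, and a cluster can be explored at query time without being stored. Suppose that the path from $v$ to $u$ leaves the cluster of $v$ at $w$. Then some proxy $z$ bids for $w$ at most as much as $v$. Hence every vertex that $v$ reaches through $w$ within its radius is also within the radius of $z$. No error is incurred.

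\paragraph{Keeping the proxy close.}
The winning proxy may be far from $w$, if its radius is much larger than that of $v$. We therefore let $v$ compete only against vertices with nearly the same radius. Then $d(z,w)$ exceeds $d(v,w)$ by at most $\delta/2$. The detour to $z$ has length $O(\delta)$, and it is paid once, at the level where the test succeeds. Each group of vertices needs its own proxies, but a vertex $w$ is relevant only to groups whose radius is within a constant factor of $h(w)$. So the total cost does not depend on the range of the weights.

\paragraph{Exact stretch, and more hops.}
The levels below the top have enough slack to absorb the detour. At the top we use a table between two samples, and an intersection of two searches bounds the sum of the distances to these samples. For Theorem~\ref{thm:hops}, we pass through $\beta-1$ successively sparser sets of proxies. Each pass costs one hop and lets the bunches grow by another factor of $n^{1/\ell}$.

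\section{Sharing Bunches}\label{sec:share}

\begin{definition}[Frames and clusters]
A \emph{frame} is a triple $(X,R,\omega)$ with $X\subseteq R\subseteq V$ and $\omega:X\to\mathbb R$. The \emph{bid} of $x\in X$ for $w\in R$ is $\phi(x,w)=d_R(x,w)-\omega(x)$. Given a set $Z\subseteq X$ of \emph{proxies}, let $\psi(w)=\min_{z\in Z}\phi(z,w)$, which is $\infty$ if $Z=\emptyset$. When $\psi(w)<\infty$, let $z(w)$ be a proxy attaining the minimum. The \emph{cluster} of $x\in X$ is
\[
  C(x)=\{w\in R:\ \phi(x,w)<\psi(w)\}.
\]
\end{definition}

Lemma~\ref{lem:search} applies to $C(x)$ with $\theta=\psi+\omega(x)$. So $C(x)$ can be explored from the stored values of $\psi$.

\begin{lemma}[Small clusters]\label{lem:proxies}
For every frame and every $\tau\ge1$, there is a set of $O(\vol(R)\log n/\tau)$ proxies such that $\vol(C(x))\le\tau$ for every $x\in X$. It can be found, along with $\psi(w)$ and $z(w)$ for all $w\in R$, in $\Ot(|X|\tau+\vol(R))$ expected time.
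\end{lemma}
\begin{proof}
Start with $Z=\emptyset$, and call $x\in X$ \emph{heavy} if $\vol(C(x))>\tau$. While there is a heavy vertex, choose one, $x$, uniformly at random, charge $\deg(w)$ to each $w\in C(x)$, and add $x$ to $Z$. Clusters only shrink, and the cluster of $x$ becomes empty. Each step charges more than $\tau$ in total.

Fix $w\in R$, and let $W$ be the current set of heavy vertices whose clusters contain $w$. This set never grows. Given that $w$ is charged in a step, the chosen vertex $x$ is uniform in $W$, and every $x'$ with $\phi(x',w)\ge\phi(x,w)$ leaves $W$. So with probability at least $1/2$, at least half of $W$ is removed. Hence $w$ is charged $O(\log n)$ times in expectation, and the expected total charge is $O(\vol(R)\log n)$. By Markov's inequality, a constant number of attempts suffices in expectation.

To implement the process, go over $X$ in random order. Test each vertex by a search that stops once the volume exceeds $\tau$. If the vertex is heavy, complete the search and update $\psi$ and $z(\cdot)$ on its cluster. A vertex that is not heavy never becomes heavy, so this is the same random process.
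\end{proof}

The next lemma is the key step. It will be applied with $h=h_{i+1}$ and $\rho=h_i(u)$, and then part~(b) implies $p_i(u)\in B_i(z)$.

\begin{lemma}[Borrowing a bunch]\label{lem:frames}
Let $h:V\to[0,\infty)$ be $1$-Lipschitz, or let $h\equiv\infty$, and let $L\ge1$. There is a family of frames in which every vertex lies in at most two of the sets $X$ and in $O(L)$ of the sets $R$, with the following property.

Let $u\ne v$, $\delta=d(u,v)$, and $0\le\rho\le L\delta$. Suppose that $h(u)>\delta$ and $h(v)>\rho+\delta$. Then some frame has $v\in X$ and $P(v,u)\subseteq R$, and in this frame all $w\in P(v,u)$ and $z\in X$ with $\phi(z,w)\le\phi(v,w)$ satisfy
\begin{itemize}
\item[\textup{(a)}] $d_R(z,w)\le d(v,w)+\delta/2$, and
\item[\textup{(b)}] $d(z,u)+\rho<h(z)$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\eps=1/(2L+6)$. The family consists of the frame $(V,V,0)$ and the frames $(X_a,R_a,h)$ for all integers $a$ with $X_a\ne\emptyset$, where
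\[
  X_a=\{x:(1+\eps)^a\le h(x)<(1+\eps)^{a+1}\},\qquad
  R_a=\{w:\tfrac12(1+\eps)^a\le h(w)\le2(1+\eps)^{a+1}\}.
\]
The sets $X_a$ are disjoint, and each vertex lies in $O(1/\eps)=O(L)$ of the sets $R_a$.

\emph{Case 1: $h(v)>\rho+3\delta$.} We use the frame $(V,V,0)$. The assumption on $z$ says that $d(z,w)\le d(v,w)$, which gives (a). It also gives $d(z,u)\le\delta$ and $d(z,v)\le2\delta$. Hence $h(z)\ge h(v)-2\delta>\rho+\delta\ge\rho+d(z,u)$, which is (b).

\emph{Case 2: $h(v)\le\rho+3\delta$.} We use the frame with $v\in X_a$. Every $w\in P(v,u)$ satisfies
\[
  2h(w)\ge h(u)+h(v)-\delta>h(v)\qquad\text{and}\qquad h(w)\le h(v)+\delta<2h(v).
\]
So $P(v,u)\subseteq R_a$, and $d_{R_a}(v,w)=d(v,w)$. The assumption on $z$ now reads
\begin{equation}\label{eq:bid}
  d_{R_a}(z,w)\le d(v,w)+h(z)-h(v).
\end{equation}
Since $z,v\in X_a$, we have $h(z)-h(v)\le\eps h(v)\le\eps(L+3)\delta=\delta/2$, which gives (a). Adding $d(w,u)+\rho$ to~\eqref{eq:bid} gives $d(z,u)+\rho\le h(z)+(\delta+\rho-h(v))<h(z)$, which is (b).
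\end{proof}

\section{The Oracle}\label{sec:oracle}

Theorems~\ref{thm:linear} and~\ref{thm:tradeoff} both follow from the next statement.

\begin{theorem}\label{thm:oracle}
Let $k\ge2$ be an integer and $j=\lfloor k/2\rfloor$. Let $s>0$ and $t\ge1$ be reals with $K=st\ge1$. Set $\lambda=1$ if $k$ is even, and $\lambda=\max\{s,t\}$ if $k$ is odd. If $K^j\lambda\ge n$, then $G$ has a $k$-stretch ADO with space $O(m+k^2n+k^2ns\log^2n)$ and query time $\Ot(\mu t)$. It can be constructed in $\Ot(m(1+s)\max\{s,t\})$ expected time.
\end{theorem}

Only the construction time is random. The other guarantees hold in the worst case.

\subsection{Construction}

\paragraph{The samples.}
Let $A_1$ contain each vertex $x$ with probability $\min\{1,\deg(x)/(\mu t)\}$. For $1\le i<j$, let $A_{i+1}$ contain each vertex of $A_i$ with probability $1/K$. Let $B_0(v)=\{x:d(v,x)<h_1(v)\}$. We need one more set $A'$:
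\begin{itemize}
\item if $k$ is even, then $A'=V$;
\item if $k$ is odd and $s\le t$, then $A'=A_1$;
\item if $k$ is odd and $s>t$, then $A'$ contains each vertex with probability $1/s$.
\end{itemize}
Let $p'(v)$ be a vertex of $A'$ nearest to $v$, let $h'(v)=d(v,A')$, and let $B'(v)=\{x:d(v,x)<h'(v)\}$. In the first case $B'(v)$ is empty, and in the second it equals $B_0(v)$.

By Section~\ref{sec:prelim} and Markov's inequality, the following hold with constant probability, and we resample until they do. For all $v$, we have $\vol(B_0(v))=O(\mu t\log n)$ and $|B_i(v)|=O(K\log n)$ for $1\le i<j$. In the third case, $|B'(v)|=O(s\log n)$. Finally,
\[
  |A_j|=O\Big(\frac{n}{tK^{j-1}}+1\Big)\qquad\text{and}\qquad |A'|=O\Big(\frac n\lambda+1\Big).
\]

\paragraph{The proxies.}
For each $1\le i<j$, the \emph{frames of level $i$} are those of Lemma~\ref{lem:frames} for $h=h_{i+1}$ and $L=j$. In each frame we choose proxies by Lemma~\ref{lem:proxies} with $\tau=\mu t$. Over all levels, the sets $R$ have total size $O(k^2n)$ and total volume $O(k^2m)$. So there are $O(k^2n\log n/t)$ proxies in all.

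\paragraph{What is stored.}
We store the following, using hash tables for the sets.
\begin{enumerate}
\item The graph, and for each $v$, the values $p_i(v),h_i(v),p'(v),h'(v)$ and the frames that contain $v$. This takes $O(m+k^2n)$ space.
\item For each frame and each $w\in R$, the values $\psi(w)$, $z(w)$, and $d_R(z(w),w)$. This takes $O(k^2n)$ space.
\item For each proxy $z$ of level $i$, the bunch $B_i(z)$ with its distances. This takes $O(k^2ns\log^2n)$ space.
\item All distances between $A_j$ and $A'$. Since $n^2/(tK^{j-1}\lambda)=ns\cdot n/(K^j\lambda)\le ns$, this takes $O(ns+n)$ space.
\item In the third case only, every $B'(v)$ with its distances. This takes $O(ns\log n)$ space.
\end{enumerate}
Computing the bunches and the sets $B'(v)$ takes $\Ot(mK+ms)$ time. Checking the sets $B_0(v)$ and choosing the proxies takes $\Ot(mt)$ expected time. Item~4 takes $|A_j|=O(s\lambda+1)$ runs of Dijkstra's algorithm. This proves the bounds on space and construction time.

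\subsection{Query}

Given $u\ne v$, we first explore $B_0(u)$ and $B_0(v)$ by Lemma~\ref{lem:search}. We then return the least of the following estimates, over both orders $(x,y)\in\{(u,v),(v,u)\}$. In each estimate, $d_y$ denotes the labels of the search in question.
\begin{itemize}
\item[(Q1)] For each $w\in B_0(y)^+$ that lies in $B_0(x)\cup B'(x)\cup\{x\}$, the estimate $d_y(w)+d(w,x)$.
\item[(Q2)] For each $1\le i<j$ and each frame of level $i$ with $y\in X$, explore $C(y)$. For each $w\in C(y)^+$:
\begin{itemize}
\item if $w\in B_0(x)\cup\{x\}$, the estimate $d_y(w)+d(w,x)$;
\item if $z=z(w)$ is defined and $p_i(x)\in B_i(z)$, the estimate
\[d_y(w)+d_R(w,z)+d(z,p_i(x))+h_i(x).\]
\end{itemize}
\item[(Q3)] The estimate $h_j(x)+d(p_j(x),p'(y))+h'(y)$.
\end{itemize}
There are $O(k)$ searches, each of volume $\Ot(\mu t)$, so the query time is $\Ot(\mu t)$. Each estimate is the length of a walk between $u$ and $v$, so the answer is at least $d(u,v)$.

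\subsection{Stretch}

\begin{proof}[Proof of Theorem~\ref{thm:oracle}]
It remains to bound the answer from above. Let $\delta=d(u,v)$, and assume for contradiction that every estimate exceeds $k\delta$. Let $\eta=\min\{h_1(u),h_1(v)\}$. The proof has three steps, one for each kind of estimate.

First, we bound the distances to the two densest samples.

\begin{claim}\label{cl:base}
We have $\eta\le\delta/2$, and $\eta+h'(x)\le\delta$ for both $x\in\{u,v\}$.
\end{claim}
\begin{proof}
Fix an order $(x,y)$, and let $w$ be the exit of $P(y,x)$ from $B_0(y)$. If $w\in B_0(x)\cup B'(x)\cup\{x\}$, then (Q1) produces $\delta$, a contradiction. So $w\ne x$, which implies $w\notin B_0(y)$, and also $w\notin B_0(x)\cup B'(x)$. Therefore
\[
  \delta=d(y,w)+d(w,x)\ge h_1(y)+\max\{h_1(x),h'(x)\}\ge\eta+\max\{\eta,h'(x)\}.\qedhere
\]
\end{proof}

Second, we show that each level costs only $\delta$, just as if all bunches were stored.

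\begin{claim}\label{cl:growth}
For every $1\le i\le j$, we have $\min\{h_i(u),h_i(v)\}\le\eta+(i-1)\delta$.
\end{claim}
\begin{proof}
For $i=1$, this is the definition of $\eta$. Let $i<j$, and choose the order $(x,y)$ so that $h_i(x)\le\eta+(i-1)\delta$. If $h_{i+1}(x)\le\delta$ or $h_{i+1}(y)\le h_i(x)+\delta$, then the claim holds for $i+1$. Suppose that neither inequality holds.

Apply Lemma~\ref{lem:frames} with $x,y$ in the roles of $u,v$, and with $\rho=h_i(x)\le j\delta$. It gives a frame of level $i$ with $y\in X$ and $P(y,x)\subseteq R$. Let $w$ be the exit of $P(y,x)$ from $C(y)$. If $w\in B_0(x)\cup\{x\}$, then (Q2) produces $\delta$, a contradiction. Hence $w\notin C(y)$ and $d(y,w)\le\delta-h_1(x)$.

Since $w\notin C(y)$ and $\phi(y,w)$ is finite, the proxy $z=z(w)$ is defined and satisfies $\phi(z,w)\le\phi(y,w)$. By part~(b) of the lemma,
\[
  d(z,p_i(x))\le d(z,x)+h_i(x)<h_{i+1}(z).
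\]
So $p_i(x)\in B_i(z)$, and (Q2) produces an estimate through $z$. By the triangle inequality and part~(a), this estimate is at most
\begin{align*}
  \delta+2h_i(x)+2d_R(z,w)
  &\le\delta+2h_i(x)+2(\delta-h_1(x))+\delta\\
  &\le4\delta+2(i-1)\delta\ \le\ 2j\delta\ \le\ k\delta .
\end{align*}
The second line uses $h_i(x)\le\eta+(i-1)\delta$, $h_1(x)\ge\eta$, and $i\le j-1$. This is a contradiction.
\end{proof}

Third, we use the table at the top level. By Claim~\ref{cl:growth}, there is an order $(x,y)$ with $h_j(x)\le\eta+(j-1)\delta$. Its estimate (Q3) is at most
\[
  \delta+2h_j(x)+2h'(y)\ \le\ (2j-1)\delta+2(\eta+h'(y)).
\]
If $k$ is even, then $h'(y)=0$, and Claim~\ref{cl:base} bounds this by $2j\delta=k\delta$. If $k$ is odd, then Claim~\ref{cl:base} bounds it by $(2j+1)\delta=k\delta$. Both cases contradict the assumption.
\end{proof}

\subsection{Choosing the Parameters}

\thmlinear*
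\begin{proof}
Let $k=2\ell-1$ and $\Lambda=k^2\log^2n$, and set $s=\mu/\Lambda$ and $t=\Lambda m^{1/\ell}/\mu$. If $t<1$, then $n^{1/\ell}<\mu/\Lambda$, so the Thorup--Zwick oracle already uses $O(\ell n^{1+1/\ell})=O(m)$ space. Otherwise, we have $K=m^{1/\ell}$ and $j=\ell-1$, and
\[
  K^j\lambda\ge m^{(\ell-1)/\ell}\,t\ge m/\mu=n.
\]
Theorem~\ref{thm:oracle} gives space $O(m+k^2n+ns\Lambda)=O(m+\ell^2n)$ and query time $\Ot(\mu t)=\Ot(m^{1/\ell})$.
\end{proof}

\thmtradeoff*
\begin{proof}
Set $s=S/n$ and $t=T/\mu$, so that $K=ST/m\ge n^{2/k}$. If $t<1$, then $S>n^{1+2/k}$, and the Thorup--Zwick oracle with $\lceil k/2\rceil$ levels suffices. Otherwise, since $\max\{s,t\}\ge\sqrt K$, we have $K^j\lambda\ge K^{k/2}\ge n$ for both parities of $k$. So Theorem~\ref{thm:oracle} applies.
\end{proof}

\section{General Hopbound}\label{sec:hops}

We now apply Lemma~\ref{lem:frames} with several sets of proxies in each frame.

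\thmhops*
\begin{proof}
Let $\kappa=\lceil\ell/\beta\rceil$ and $\tau=n^{1/(\beta\kappa)}\le n^{1/\ell}$. Take the Thorup--Zwick hierarchy $V=A_0\supseteq\dots\supseteq A_{\kappa-1}\supseteq A_\kappa=\emptyset$ with sampling rate $n^{-1/\kappa}$. Its bunches have size $\Ot(\tau^\beta)$, and $h_\kappa\equiv\infty$.

\paragraph{The construction.}
For each $0\le i<\kappa$, take the frames of Lemma~\ref{lem:frames} for $h=h_{i+1}$ and $L=\kappa$. In each frame, let $Z_0=X$. For $1\le b<\beta$, let $Z_b$ be the proxies of Lemma~\ref{lem:proxies} for the volume bound $\tau^b$, with clusters $C_b(\cdot)$ and minimizers $z_b(\cdot)$. For every $0\le b<\beta$, the total size of the sets $Z_b$ over all frames is $\Ot(m/\tau^b)$.

The pivots of a vertex $w$ are $w$ itself, all $p_i(w)$, and all $z_b(w)$ over all frames. There are $O(\beta\kappa^2)$ of them. The set $H$ contains the following pairs, with their exact distances:
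\begin{itemize}
\item each vertex with each of its pivots;
\item in each frame and for $1\le b<\beta$, each $z\in Z_{b-1}$ with each $w\in C_b(z)^+$;
\item in each frame of level $i$, each $z\in Z_{\beta-1}$ with each $c\in B_i(z)$.
\end{itemize}
A vertex of $Z_{b-1}$ contributes $\Ot(\tau^b)$ pairs, for $1\le b\le\beta$. Hence $|H|=\Ot(m\tau)$.

\paragraph{The level.}
Let $u\ne v$ and $\delta=d(u,v)$. The inequality $\min\{h_i(u),h_i(v)\}\le i\delta$ holds for $i=0$ and fails for $i=\kappa$. Take an $i$ for which it holds while it fails for $i+1$, and name the endpoints $x,y$ so that $h_i(x)\le i\delta$. Then $h_{i+1}(x)>\delta$ and $h_{i+1}(y)>h_i(x)+\delta$. We work in the frame given by Lemma~\ref{lem:frames} for $x,y$ and $\rho=h_i(x)$.

\paragraph{The walk.}
We find vertices $w_0,w_1,\dots$ in order along $P(y,x)$, and vertices $z_b\in Z_b$, such that
\begin{equation}\label{eq:inv}
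  \phi(z_b,w_b)\le\phi(y,w_b).
\end{equation}
Start with $w_0=z_0=y$. Let $1\le b<\beta$. If the part of $P(y,x)$ from $w_{b-1}$ to $x$ lies in $C_b(z_{b-1})$, then $(z_{b-1},x)\in H$, and we end the walk with this hop. Otherwise, let $w_b$ be the first vertex of this part outside $C_b(z_{b-1})$, and let $z_b=z_b(w_b)$. Then
\[
  \phi(z_b,w_b)\le\phi(z_{b-1},w_b)\le\phi(z_{b-1},w_{b-1})+d(w_{b-1},w_b)\le\phi(y,w_b),
\]
so~\eqref{eq:inv} is maintained. The step from $z_{b-1}$ to $w_b$ is trivial or belongs to $H$: either $w_b\in C_b(z_{b-1})^+$, or $w_b=w_{b-1}$ and $z_{b-1}$ is one of its pivots.

If the walk does not end early, then~\eqref{eq:inv} and Lemma~\ref{lem:frames}(b) give $p_i(x)\in B_i(z_{\beta-1})$. We obtain the walk
\[
  y\to w_1\to z_1\to w_2\to z_2\to\dots\to z_{\beta-1}\to p_i(x)\to x .
\]
The steps $w_b\to z_b$ and $p_i(x)\to x$ join a vertex to one of its pivots, and the other $\beta$ steps are the hops. By Lemma~\ref{lem:frames}(a), we have $d(w_b,z_b)\le3\delta/2$. So, whether or not it ends early, the walk has length at most
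\[
  \delta+2\sum_{b\ge1}d(w_b,z_b)+2h_i(x)\ \le\ \big(1+3(\beta-1)+2(\kappa-1)\big)\delta\ =\ k\delta .
\]

\paragraph{The hopset.}
For each pair $(z,w)\in H$ and each pivot $p$ of $w$, add the pair $(z,p)$, doing so for both orientations. This multiplies the size by $O(1)$. Each subwalk $z_{b-1}\to w_b\to z_b$ can now be replaced by one edge that is no longer. The resulting walk has at most $\beta+1$ edges.
\end{proof}

\section{A Lower Bound for the Product}\label{sec:lower}

\begin{definition}[Lookup oracle]\label{def:lookup}
A \emph{lookup oracle} with $r\ge1$ \emph{patterns} stores a set $H$ of pairs with weights $w_H(x,y)\ge d(x,y)$. We set $w_H(x,x)=0$, and $w_H=\infty$ on the other pairs outside $H$. Each vertex $v$ has a list $\mathcal M(v)$ of at most $a_0$ vertices and, for $1\le i\le r$, lists $\mathcal P_i(v)$ and $\mathcal Q_i(v)$ of at most $a_i$ and $b_i$ vertices. All these bounds are at least $1$. The answer to $(u,v)$ is the least of the values
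\begin{align*}
 &d(u,x)+d(x,v) && \text{for } x\in\mathcal M(u)\cap\mathcal M(v),\\
 &d(u,x)+w_H(x,y)+d(y,v) && \text{for } 1\le i\le r,\ x\in\mathcal P_i(u),\ y\in\mathcal Q_i(v).
\end{align*}
The \emph{space} is $S=m+|H|$, and the \emph{query cost} is $T=a_0+\sum_{i=1}^r a_ib_i$.
\end{definition}

The lists and the distances to their members take no space in this model. The oracle of Section~\ref{sec:oracle} yields a lookup oracle with $O(k)$ patterns and query cost $\Ot(\mu t)$. Its list $\mathcal M(v)$ is the union of the sets explored from $v$, and in each pattern one of the two lists is a single vertex.

\thmlower*
\begin{proof}
We follow the charging argument of~\cite{KR26}, with a separate threshold for each list. Take a graph from Conjecture~\ref{conj:girth}, with girth $g$, and let $c=\lfloor g/(k+1)\rfloor-1$. Then $(k+1)c<g$, $c=O(\log n)$, and $\Delta^c=\Omega(m^{2/(k+1)})$. Balls of radius $c$ are trees, so there are at least $n\Delta^c$ ordered pairs at distance $c$.

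First, we discard some of these pairs. Let $\theta(a)=\lceil\log_\Delta(4(r+1)a)\rceil$, so that $\Delta^{\theta(a)}=O(ra)$. Discard $(u,v)$ if, for some $x\in\mathcal P_i(u)$, the paths $P(u,x)$ and $P(u,v)$ share their first $\theta(a_i)$ edges. Do the same for $\mathcal M(u)$, and from the other end for $\mathcal Q_i(v)$ and $\mathcal M(v)$, each with its own size bound. A rule with size bound $a$ discards at most $na\Delta^{c-\theta(a)}\le n\Delta^c/(4(r+1))$ pairs. There are $2(r+1)$ rules, so at least $n\Delta^c/2$ pairs remain.

Second, consider the answer to a remaining pair $(u,v)$, and expand its steps into shortest paths. This gives a walk with at most $kc$ edges. Its union with $P(u,v)$ has fewer than $g$ edges and is thus a tree, so the walk covers every edge of $P(u,v)$. Its first step covers a prefix of $P(u,v)$ that is shorter than the corresponding threshold, and likewise its last step covers a short suffix.

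If the answer comes from $\mathcal M$, then $c<2\theta(a_0)$, so $T=\Omega(\Delta^{c/2}/r)$ and we are done. If some pattern has $\theta(a_i)+\theta(b_i)\ge c$, then $T=\Omega(\Delta^c/r^2)$, and we are done because $S\ge m$. So assume that neither happens. Then the answer uses a pattern $i$ and a stored pair $(x,y)$ with $d(x,y)\le kc$. The path $P(x,y)$ contains the nonempty subpath $Q$ obtained from $P(u,v)$ by deleting its first $\theta(a_i)$ and last $\theta(b_i)$ edges. Charge $(u,v)$ to $(x,y)$.

Third, fix a stored pair and a pattern $i$. There are at most $2kc$ choices for the directed subpath $Q$, and each extends to at most $\Delta^{\theta(a_i)+\theta(b_i)}=O(r^2a_ib_i)$ pairs $(u,v)$. Summing over $i$, each stored pair is charged $O(r^2T\log n)$ times. Hence $S\cdot T=\Omega(n\Delta^c/(r^2\log n))=\Omt(m^{1+2/(k+1)})$.
\end{proof}

\section{Discussion}\label{sec:discussion}

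\paragraph{Polylogarithmic query time.}
Theorem~\ref{thm:tradeoff} shows that, up to an additive $1$ in the stretch, the stretch--space curve can be achieved as a bound on the product of space and query time. It does not decide whether the curve is optimal for general ADOs with $\Ot(1)$ query time. Theorem~\ref{thm:lower} concerns only lookup oracles, so that question remains open.

\paragraph{Open problems.}
Theorem~\ref{thm:lower} gives no bound on the product once $T$ exceeds $m^{1/(k+1)}$, since two searches can then meet in the middle on its hard graphs. This leaves room to improve Theorem~\ref{thm:linear}.

\begin{problem}
For large $k$, do sparse graphs have $k$-stretch ADOs with space $\Ot(m)$ and query time $m^{(2-\alpha)/k}$, for an absolute constant $\alpha>0$?
\end{problem}

Our construction computes all the bunches and then keeps only those of the proxies. Its running time is therefore governed by $S\cdot T$ rather than by $S$.

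\begin{problem}
Can the oracle of Theorem~\ref{thm:tradeoff} be constructed in $\Ot(S)$ time?
\end{problem}

Finally, the additive term in Theorem~\ref{thm:hops} dominates when $\beta$ exceeds $\sqrt\ell$. We do not know how far it can be reduced.

\end{document}
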